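\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fol}{\mbox{\rm F\o l}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Random walks on nilpotent-by-polycyclic groups\\ and the volume of confined paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on every finitely generated nilpotent-by-polycyclic group the F\o lner function determines the return probability of simple random walk, up to constant factors in the exponent. For nilpotent-by-nilpotent groups, both quantities are given by a volume function. So is the return probability of every walk $\mu_{S,a}$ that makes power law jumps along the generators. When the kernel is an abelian torsion group, we compute this volume, and simple random walk has one of the familiar exponents $d/(d+2)$ with $d$ an integer. For torsion-free abelian kernels this pattern fails. We exhibit abelian-by-nilpotent groups whose return probabilities are $\exp(-n^{3/5}(\log n)^{4/5})$ and $\exp(-n^{13/17})$. The main tool is an isoperimetric inequality for nilpotent groups whose constants do not depend on the number of generators.
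\end{abstract}

\section{Introduction}

A symmetric probability measure $\mu$ on a finitely generated group $G$ drives a random walk whose law at time $n$ is the convolution power $\mu^{(n)}$. Since Kesten \cite{Ke}, a basic problem has been to read the decay of $\mu^{(2n)}(e)$ from the structure of $G$. On amenable groups, upper bounds come from isoperimetric inequalities and lower bounds come from test functions. For solvable groups of exponential growth, the two have mostly been matched one family at a time. This paper matches them on a class that contains all finitely generated metabelian groups, amenable linear groups and abelian-by-polycyclic groups.

\subsection{The measures $\mu_{S,a}$}

Let $S=(s_1,\dots,s_k)$ generate $G$ and let $a=(\alpha_i)_1^k\in(0,\infty]^k$. Following Saloff-Coste and Zheng \cite{SCZ}, set
$$\mu_{S,a}=\frac1k\sum_{i=1}^k\sum_{m\in\Z}\mu_i(m)\mathbf 1_{s_i^m},\qquad \mu_i(m)=c(\alpha_i)(1+|m|)^{-1-\alpha_i},$$
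where $\mu_i$ is a probability measure, taken uniform on $\{0,\pm1\}$ if $\alpha_i=\infty$. These walks were studied on nilpotent groups in \cite{SCZ}, where it is asked what happens on other groups. Groups of polynomial growth were treated in \cite{CKSWZ}.

We write $f\asymp g$ if $f/g$ is bounded above and below for large values of the variable, and $f\lesssim g$ if it is bounded above. We write $f\simeq g$ if $c_1f(c_2t)\le g(t)\le c_3f(c_4t)$ for large $t$. When all $\alpha_i$ are infinite, $\mu_{S,a}$ drives a lazy simple random walk, and we put $\Phi_G(n)=\mu_{S,a}^{(2n)}(e)$. Up to $\simeq$, this is the return probability of every symmetric measure with generating support and finite second moment \cite{PSC}. The F\o lner function is
$$\Fol_G(r)=\min\{\#\Omega:\ \emptyset\ne\Omega\subset G,\ \#(\Omega s_i\triangle\Omega)\le\#\Omega/r,\ 1\le i\le k\}.$$

\subsection{The main result in its simplest form}

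\begin{theo}\label{th-main1}
Let $G$ be an infinite finitely generated group with a nilpotent normal subgroup $N$ such that $G/N$ is virtually polycyclic. Then
\begin{equation}\label{PhiFol}
-\log\Phi_G(n)\asymp\inf_{r\ge1}\Big\{\frac n{r^2}+\log\Fol_G(r)\Big\}.
\end{equation}
Further, either $N$ can be chosen so that $G/N$ is virtually nilpotent, or
$$\log\log\Fol_G(r)\asymp r\quad\mbox{and}\quad\Phi_G(n)\simeq\exp\big(-n/(\log n)^2\big).$$
\end{theo}

The subgroup $N$ need not be finitely generated, it may have torsion, and the extension need not split. Formula (\ref{PhiFol}) says that, on this class, the bound on $\Phi_G$ given by Cheeger's inequality is always sharp.

\subsection{Confined paths}

Assume now that $G/N$ is virtually nilpotent. For $t\ge2$, set
$$F_i(t)=\begin{cases}t^{1/\alpha_i}&\mbox{if }\alpha_i<2,\\ [t\log(e+t)]^{1/2}&\mbox{if }\alpha_i=2,\\ t^{1/2}&\mbox{if }\alpha_i>2,\end{cases}$$
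and
$$B(t)=\{s_i^m:\ 1\le i\le k,\ |m|\le F_i(t)\}\cup\{g:\ |g|_S\le t^{1/2}\}.$$

\begin{defin}
For an integer $p$, let $V_p(t)$ be the number of endpoints of the paths in the Cayley graph of $(G,S)$ that start at $e$, have length at most $t^p$, and stay in $B(t)^pN$.
\end{defin}

Only the projection of the path to $G/N$ is confined.

\begin{theo}\label{th-main2}
Let $G$ be an infinite group generated by $S$, with a nilpotent normal subgroup $N$ such that $G/N$ is virtually nilpotent. For every $a\in(0,\infty]^k$ and every large enough $p$,
$$-\log\mu_{S,a}^{(n)}(e)\asymp\inf_{t\ge2}\Big\{\frac nt+\log V_p(t)\Big\}.$$
If all $\alpha_i$ are infinite, then $\log\Fol_G(r)\simeq\log V_p(r^2)$.
\end{theo}

The random walk problem is thus reduced to counting. We carry out the count in two situations.

\subsection{Weight systems and the value of $D$}

Suppose first that $H=G/N$ is torsion-free nilpotent and that no $\alpha_i$ equals $2$. As in \cite{SCZ}, give $s_i$ the weight $1/\min\{\alpha_i,2\}$, and give a commutator the sum of the weights of its letters. Let $\bar w_1<\bar w_2<\cdots$ be the weight values, and let $H_j^{\mathfrak w}$ be generated by the commutators of weight at least $\bar w_j$. Let $R_j$ be the torsion-free rank of $H^{\mathfrak w}_j/H^{\mathfrak w}_{j+1}$. The exponent found in \cite{SCZ} for the walk on $H$ is $\sum\bar w_jR_j$. The walk on $G$ is governed by a part of this sum.

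\begin{theo}\label{th-tor}
In the setting of {\em Theorem \ref{th-main2}}, assume that $N$ is an infinite abelian torsion group. Then there are $D>0$ and $D'\ge0$ such that $\log V_p(t)\asymp t^D(\log t)^{D'}$ and
$$\mu_{S,a}^{(n)}(e)\simeq\exp\big(-n^{D/(D+1)}(\log n)^{D'/(D+1)}\big).$$
If all $\alpha_i>2$, then $2D$ is an integer. If no $\alpha_i$ equals $2$, then $D'=0$. If, in addition to the latter condition, $G/N$ is torsion-free nilpotent, then $D=\sum\bar w_je_j$ with integers $0\le e_j\le R_j$.
\end{theo}

Formula (\ref{hilb}) below gives $D$ and $D'$ in terms of the module $N$.

\begin{cor}\label{cor-tor}
Let $G$ be a finitely generated group with an abelian torsion normal subgroup $N$ such that $G/N$ is virtually polycyclic. Then $\Phi_G(n)$ is $\simeq$-equivalent to
$$n^{-d/2},\qquad\exp\big(-n^{d/(d+2)}\big)\qquad\mbox{or}\qquad\exp\big(-n/(\log n)^2\big),$$
where $d$ is an integer.
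\end{cor}

\subsection{Torsion-free kernels}

Wreath products with lamps in $\Z$ have $\Phi_G(n)\simeq\exp(-n^{d/(d+2)}(\log n)^{2/(d+2)})$ when the base has growth of degree $d$ \cite{PSCw}. One could expect this to be the only new behavior when the abelian kernel is allowed to be torsion-free. This is false.

Fix $\ell\ge1$. Let $\psi$ be the automorphism of the field $\mathbb Q(z_1,\dots,z_\ell)$ given by $\psi(z_i)=z_iz_{i+1}$ for $i<\ell$ and $\psi(z_\ell)=z_\ell$. Let $G_\ell$ be the group of permutations of this field generated by
$$u:f\mapsto f+1,\qquad x:f\mapsto z_1f,\qquad y:f\mapsto(1-z_1)\psi(f).$$
The translations in $G_\ell$ form a torsion-free abelian normal subgroup. The quotient $\langle x,y\rangle\cong\Z^\ell\rtimes\Z$ is nilpotent of class $\ell$. The group $G_1$ is Baumslag's finitely presented metabelian group, and for $\ell=2$ the quotient is the Heisenberg group.

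\begin{theo}\label{th-exa}
We have
$$\log\Fol_{G_2}(r)\asymp r^3(\log r)^2,\qquad\Phi_{G_2}(n)\simeq\exp\big(-n^{3/5}(\log n)^{4/5}\big).$$
For $\ell\ge3$, with $\gamma=\frac{\ell(\ell+1)}2+\frac12$, we have
$$\log\Fol_{G_\ell}(r)\asymp r^{\gamma},\qquad\Phi_{G_\ell}(n)\simeq\exp\big(-n^{\gamma/(\gamma+2)}\big).$$
In particular, $\Phi_{G_3}(n)\simeq\exp(-n^{13/17})$.
\end{theo}

The factor $(\log r)^2$ comes from the rational approximations of a random rotation angle. The extra $1/2$ comes from square root cancellation in Weyl sums.

\subsection{Some background on random walks}

The function $\Phi_G$ is known for polycyclic groups \cite{Al,CGP}, solvable minimax groups \cite{KL}, many wreath products \cite{PSCw,Er} and free solvable groups \cite{SCZs}. Jacoboni \cite{Ja} characterized the metabelian groups with $\Phi_G(n)\simeq\exp(-n^{1/3})$ and gave bounds in terms of Krull dimension.

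The work closest to Theorem \ref{th-main2} is that of Erschler and Zheng \cite{EZ}. They prove an isoperimetric inequality and use it to construct nilpotent-by-cyclic groups with $\log\Fol_G(r)\simeq r+\tau(r)$, for any non-decreasing $\tau$ of polynomial growth. They also obtain the return probabilities of these groups. Hence no list of behaviors can replace the function $V_p$ in Theorem \ref{th-main2}. Fractional exponents are not new in themselves. The point of Theorem \ref{th-exa} is that they occur among finitely generated abelian-by-nilpotent groups, which form a countable class \cite{Ha}.

Our lower bounds on return probabilities follow the idea of F\o lner pairs from \cite{CGP}. The upper bounds use the pseudo-Poincar\'e inequality and the coordinates of \cite{SCZ}, together with a new inequality, Theorem \ref{th-iso}. It gives a sharp lower bound on the size of an almost invariant set in a nilpotent group, without any knowledge of the relations among the generators.

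Two questions are left open. We have no closed form for $V_p$ for a general torsion-free abelian kernel. In the second case of Theorem \ref{th-main1}, we do not treat long jumps.

\section{Approximate coordinates and confined paths}

The letters $c,C$ denote positive constants that may change from line to line and never depend on $t$, $r$ or $n$. For a subset $Z$ of a group, $Z^{[L]}$ is the set of products of at most $L$ elements of $Z\cup Z^{-1}$. We use $[g,h]=g^{-1}h^{-1}gh$, and $\gamma_j$ denotes the $j$-th term of the lower central series.

\subsection{Commutator collection}

\begin{lem}\label{lem-coll}
Let $Z\neq\emptyset$ be a finite subset of a nilpotent group of class at most $s$. Let $Z'$ be the set of left-normed commutators of length $2,\dots,s$ in $Z^{\pm1}$. Let $L\ge1$.
\begin{itemize}
\item[(i)] A word of length at most $L$ over $Z^{\pm1}$, all of whose exponent sums vanish, represents an element of $(Z')^{[(L+1)^{s+2}]}$.
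\item[(ii)] $\log\#Z^{[L]}\le(2\#Z)^C\log(2L)$, where $C$ depends only on $s$.
\end{itemize}
\end{lem}

\begin{proof}
The word can be sorted by at most $L^2$ exchanges of adjacent letters. Its value is therefore a product of at most $L^2$ conjugates of elements of $Z'$ by words of length at most $L$. Expand such a conjugate using $g^{-1}zg=z[z,g]$. The factors are indexed by the subsequences of the conjugating word, and those indexed by at least $s-1$ letters are trivial. At most $(L+1)^s$ factors remain. This proves (i).

By (i), $\#Z^{[L]}\le(2L+1)^{\#Z}\,\#(Z')^{[(2L+1)^{s+2}]}$. The set $Z'$ has at most $s(2\#Z)^s$ elements and generates a group of smaller class, so (ii) follows by induction.
\end{proof}

We use the following result of Saloff-Coste and Zheng.

\begin{theo}[{\cite[Theorem 2.10]{SCZ}}]\label{th-SCZ}
Let a nilpotent group be generated by a finite tuple $Y$. Attach to each $y\in Y$ a function $F_y(t)=t^w[\log(e+t)]^{w'}$, where $w>0$ and $w'\ge0$ depend on $y$. For a formal commutator $\mathbf c$, let $F_{\mathbf c}$ be the product of the $F_y$ over its letters. There is a constant $C$ with the following property. If $g$ is given by a word in which each formal commutator $\mathbf c$ occurs at most $F_{\mathbf c}(t)$ times, $t\ge1$, then $g$ is a product of at most $C$ powers $y^j$ with $|j|\le CF_y(t)$.
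\end{theo}

\subsection{Coordinates on the quotient}\label{sec-coord}

Until the end of Section \ref{sec-low}, $G,N,S,a$ are as in Theorem \ref{th-main2}. Fix a normal subgroup $G_0\supset N$ of finite index $\kappa$ in $G$ such that $H=G_0/N$ is torsion-free nilpotent. Bars denote images in $H$. Write $G=\bigsqcup_{\tau\in T}G_0\tau$ with $e\in T$.

Let $Y$ consist of the elements $\tau s_i^\kappa\tau^{-1}$, with weight function $F_i$, and of a finite generating set of $G_0$, with weight function $t^{1/2}$. If $G/N$ is torsion-free nilpotent, we simply take $G_0=G$ and $Y=S$. In both cases $F_y(t)\ge t^{1/2}$, and $y^j\in B(t)^C$ for $|j|\le F_y(t)$. For $\tau\in T$ and $m\in\Z$, Euclidean division by $\kappa$ gives
\begin{equation}\label{schreier}
\tau s_i^m=y^jg'\tau',\qquad y=\tau s_i^\kappa\tau^{-1},\quad|j|\le|m|,\quad\tau'\in T,
\end{equation}
with $g'$ in a fixed finite subset of $G_0$.

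List the functions $F_{\mathbf c}$ in increasing order of growth as $\mathbf F_1,\mathbf F_2,\dots$. Let $H_j^{\mathfrak w}$ be generated by the images of the commutators with $F_{\mathbf c}\gtrsim\mathbf F_j$. This is a central series, and $[H_i^{\mathfrak w},H_j^{\mathfrak w}]\subset H_m^{\mathfrak w}$ if $\mathbf F_m\lesssim\mathbf F_i\mathbf F_j$ \cite[Sections 2.1 and 6.1]{SCZ}.

Choose a Malcev basis $x_1,\dots,x_d$ adapted to the isolators of these subgroups. Thus $H_i=\langle x_i,\dots,x_d\rangle$ is a central series with infinite cyclic factors that passes through all the isolators. Put $L_i=\mathbf F_j$, where $j$ is the largest index such that a positive power of $x_i$ lies in $H_j^{\mathfrak w}$. Then
$$t^{1/2}\lesssim L_1\lesssim\cdots\lesssim L_d,$$
and $\mathbf F_j$ occurs in this list $\mbox{rank}(H_j^{\mathfrak w}/H_{j+1}^{\mathfrak w})$ times.

Every element of the real Malcev completion $\mathbb H$ of $H$ is uniquely of the form $h=x_1^{h_1}\cdots x_d^{h_d}$, and $H$ corresponds to integer coordinates. Set
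$$|h|_t=\max_i|h_i|/L_i(t),\qquad Q_t(K)=\{h\in H:\ |h|_t\le K\}.$$
For $h\in H$, fix a lift $\hat h\in G_0$ written as a product of as few powers $y^j$, $|j|\le F_y(t)$, as possible. This lift depends on $t$.

\begin{lem}\label{lem-geo}
For each integer $K\ge1$ there is $C$ such that the following hold for all $t\ge2$.
\begin{itemize}
\item[(i)] If $g,h\in\mathbb H$ and $|g|_t,|h|_t\le K$, then $|gh|_t,|g^{-1}|_t\le C$ and
$$C^{-1}|g^{-1}h|_t\le\max_i|g_i-h_i|/L_i(t)\le C|g^{-1}h|_t.$$
\item[(ii)] $|\bar y^{\pm1}|_t\le C/F_y(t)$ for $y\in Y$. If the sum of $1/F_y(t)$ over the letters of a word $w$ is at most $K$, then $|\bar w|_t\le C$.
\item[(iii)] If $g\in G_0$, $\tau\in T$ and $g\tau\in B(t)^KN$, then $|\bar g|_t\le C$.
\item[(iv)] If $h\in Q_t(K)$, then $\hat h$ is a product of at most $C$ powers $y^j$ with $|j|\le F_y(t)$, and $\hat h\in B(t)^C$.
\end{itemize}
\end{lem}

\begin{proof}
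The bracket $[\log x_i,\log x_j]$ is a combination of vectors $\log x_m$ with $m>i,j$ and $L_m\gtrsim L_iL_j$. So the structure constants in the basis $L_i(t)\log x_i$ are bounded uniformly in $t$. In the coordinates $h_i/L_i(t)$, product and inverse are therefore polynomial maps with uniformly bounded degrees and coefficients. This gives (i).

The element $\bar y^{\pm1}$ involves only those $x_i$ with $L_i\gtrsim F_y$, which gives the first part of (ii). By (i) and induction on the length, the prefixes of a word stay in $Q_t(1)$ as long as the sum of the $1/F_y(t)$ is below a small constant. A general $w$ as in (ii) splits into boundedly many such words and single letters.

Let $\tau\in T$ and $b\in B(t)$. Then $\tau b=w\tau'$, where the sum of $1/F_y(t)$ over the letters of $w$ is bounded. For $b=s_i^m$ this is (\ref{schreier}). For $|b|_S\le t^{1/2}$, the word $w$ can be taken of length at most $Ct^{1/2}$. Hence (iii) follows from (ii).

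Finally, a fixed power of $x_i$ is a fixed word in commutators with $F_{\mathbf c}\gtrsim L_i$. So $h\in Q_t(K)$ is given by a word in which each $\mathbf c$ occurs at most $F_{\mathbf c}(Ct)$ times, and Theorem \ref{th-SCZ} gives (iv).
\end{proof}

By (i), for fixed $K$ and $\delta>0$, the box $Q_t(K)$ is covered by a bounded number of left translates of $Q_t(\delta)$.

\subsection{Confined paths and conjugates}

\begin{pro}\label{pro-conj}
For each $p$ there are $K$ and a finite set $U\subset N$ such that, for $t\ge2$,
$$V_p(t)\le t^K\,\#\Sigma_t^{[t^K]},\qquad\mbox{where }\ \Sigma_t=\{\hat hu\hat h^{-1}:\ h\in Q_t(K),\ u\in U\}.$$
\end{pro}

\begin{proof}
Call a word over $Y^{\pm1}$ {\em $K$-confined} if its length is at most $t^K$ and all its prefixes project into $Q_t(K)$. Call it a {\em loop} if its value lies in $N$. We say ``confined'' when $K$ is bounded independently of $t$. By Lemma \ref{lem-geo}, the inverse of a confined word and the product of two confined words are confined. So is the word $\hat h$ when $|h|_t$ is bounded.

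By Lemma \ref{lem-geo}(iii), each element counted by $V_p(t)$ equals $w\tau$ with $w$ confined and $\tau\in T$. Write $w=(w\hat h^{-1})\hat h$ with $h=\bar w$. There are at most $t^C$ choices for $(h,\tau)$. It remains to show that the values of confined loops lie in $\Sigma_t^{[t^K]}$ for a suitable $K$.

We first fill a confined loop $w$. Join the projections of its successive prefixes by one-parameter arcs in $\mathbb H$. Contract the resulting closed curve by multiplying all coordinates by $\lambda\in[0,1]$. This gives a map of the unit square into $\{|h|_t\le C\}$ that sends three sides to the identity. A fixed left-invariant Riemannian metric has polynomial coefficients in these coordinates, so the map is $t^C$-Lipschitz.

Subdivide the square into a grid of at most $t^{C}$ cells whose images have bounded diameter, and replace the image of each vertex by a nearby point of $H$. Label each edge by a word of bounded length joining its endpoints. We do this so that three sides carry the empty word and the fourth carries $w$. Let $U$ be a fixed finite subset of $N$ containing the values of all loops as short as the cell boundaries. Reading the cells one after another shows that
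\begin{equation}\label{fill}
w\mbox{ is a product of at most }t^C\mbox{ elements }gug^{-1},\quad u\in U,\ g\mbox{ confined.}
\end{equation}

We now show by induction on $j$ that the values of confined loops lie in $\Sigma_t^{[t^{K}]}\gamma_j(N)$, where $K$ and $U$ depend on $j$ and on the confinement constant. This is trivial for $j=1$. In (\ref{fill}), write $g=w'\hat h$, where $h=\bar g$ and $w'$ is a confined loop. Modulo $\gamma_{j+1}(N)$, the element $gug^{-1}=w'(\hat hu\hat h^{-1})w'^{-1}$ depends only on the class of $w'$ modulo $\gamma_j(N)$. We apply the induction hypothesis to $w'$ and obtain the claim for $j+1$. Since $N$ is nilpotent, the proposition follows.
\end{proof}

\section{Volume estimates}\label{sec-vol}

In this section $N$ is abelian and is written additively. Since $H$ is finitely presented, $N$ is a finitely generated left $\Z H$-module. Fix generators $u_1,\dots,u_q$. For a finite set $\Omega\subset H$, let $W(\Omega,M)$ be the number of distinct sums
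$$\sum_{h\in\Omega}\sum_{j=1}^qm_{h,j}\,hu_j,\qquad m_{h,j}\in\Z,\quad|m_{h,j}|\le M.$$

\begin{lem}\label{lem-W}
Fix $K$. Let $\Omega_t\subset Q_t(K)$ contain a left translate of $Q_t(1/K)$, and let $t^{1/K}\le M_t\le t^K$. Then, for $p$ large enough,
$$\log V_p(t)\asymp\log t+\log W(\Omega_t,M_t).$$
\end{lem}

\begin{proof}
We have $W(h\Omega,M)=W(\Omega,M)$ and $W(\Omega\cup\Omega',M)\le W(\Omega,M)W(\Omega',M)$. Expansion in base $M$ gives $W(\Omega,M^j)\le W(\Omega,M)^j$ for integers $M\ge2$. By the covering property of the boxes, the order of magnitude of $\log W(\Omega_t,M_t)$ does not depend on the choice of $K,\Omega_t,M_t$. The upper bound on $V_p$ now follows from Proposition \ref{pro-conj}.

Conversely, by Lemma \ref{lem-geo}(iv), every sum counted by $W(Q_t(1),t)$ is counted by $V_p(t)$ if $p$ is large. Also $V_p(t)\ge t^{1/2}$, because $G$ is infinite.
\end{proof}

\subsection{Torsion kernels}

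Assume that $N$ is torsion. It then has finite exponent, so that $N=(AH)^q/J$, where $A$ is a finite quotient ring of $\Z$ and $J$ is a submodule. We call the pairs $(h,j)\in H\times\{1,\dots,q\}$ {\em monomials}. They form an $A$-basis of $(AH)^q$.

Well-order $\Z$ by
$$0\prec1\prec2\prec\cdots\prec-1\prec-2\prec\cdots,$$
and order monomials lexicographically according to $(h_1,\dots,h_d,j)$. A monomial is {\em reducible} if it is congruent modulo $J$ to an $A$-linear combination of smaller monomials. Otherwise it is {\em standard}.

The next lemma is a form of the leading coefficient method used for polycyclic group rings in \cite{Ha,BCM}.

\begin{lem}\label{lem-gro}
There are an integer $b_*\ge1$ and a finite set $E\subset H$ such that:
\begin{itemize}
\item[(i)] whether $(h,j)$ is standard depends only on $j$ and on the truncated coordinates $\max\{-b_*,\min\{h_i,b_*\}\}$, $1\le i\le d$;
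\item[(ii)] a reducible monomial $(h,j)$ is congruent modulo $J$ to a combination of smaller monomials of the form $(hg,j')$ with $g\in E$.
\end{itemize}
\end{lem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Write $x=x_1$ and $\mathcal M=(AH_2)^q$, so that $(AH)^q=\bigoplus_bx^b\mathcal M$. Set
$$J_b=\Big\{\rho\in\mathcal M:\ x^b\rho\in J+\sum_{b'\prec b}x^{b'}\mathcal M\Big\}.$$
This is an $AH_2$-submodule, since $H_2$ is normal. For $h'\in H_2$, the monomial $(x^bh',j)$ is reducible for $J$ if and only if $(h',j)$ is reducible for $J_b$.

Multiplication by powers of $x$ shows that $J_b\subset J_{b+1}$ for $b\ge0$ and that $J_b=J_{-1}$ for $b<0$. The ring $AH_2$ is Noetherian \cite{Ha}, so there is $b_0\ge0$ with $J_b=J_{b_0}$ for $b\ge b_0$. The induction hypothesis for $J_{-1},\dots,J_{b_0}$ gives (i).

Let $(x^bh',j)$ be reducible. By induction, $J_b$ contains an element $h'\rho$ equal to $(h',j)$ plus smaller monomials, where $\rho$ has support in a fixed finite set. Thus $\rho\in J_b$, and there are only finitely many possible $\rho$. For each such $\rho$ and each $b\in[-1,b_0]$ with $\rho\in J_b$, fix an element
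$$x^b\tilde\rho\in J\cap\Big(x^b\rho+\sum_{b'\prec b}x^{b'}\mathcal M\Big).$$
The $\tilde\rho$ chosen for $b_0$ has the same property for all $b>b_0$. The one chosen for $-1$ has it for all $b<-1$. Now $x^bh'\tilde\rho\in J$ equals $(x^bh',j)$ plus smaller monomials. Since $\tilde\rho$ ranges over a finite set, (ii) follows.
\end{proof}

A reduction step can increase the later coordinates. The next lemma shows that these increases do not accumulate too fast.

\begin{lem}\label{lem-lyap}
There is $\delta>0$ such that, for $t\ge2$, every monomial $(h,j)$ with $h\in Q_t(\delta)$ is congruent modulo $J$ to a combination of standard monomials $(h',j')$ with $h'\in Q_t(1)$.
\end{lem}

\begin{proof}
Let $b$ bound the absolute values of the coordinates of the elements of $E$. Put $\chi(m)=m$ for $m\ge0$ and $\chi(m)=b+|m|$ for $m<0$. This function is $(b+1)$-Lipschitz on $\Z$. Moreover, $\chi(m')\le\chi(m)-1$ whenever $m'\prec m$ and $|m-m'|\le b$. For a large constant $\lambda$, set
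$$\omega(h)=\sum_{i=1}^d\lambda^{-i}\chi(h_i)/L_i(t).$$

Let $|h|_t\le1$, let $g\in E\setminus\{e\}$, and suppose that $(hg,j')$ is smaller than $(h,j)$. Let $i$ be the first coordinate at which $h$ and $hg$ differ. Then $g\in H_i$, $(hg)_i=h_i+g_i\prec h_i$, and $|g|_t\le C/L_i(t)$. In passing from $h$ to $hg$, the $i$-th term of $\omega$ decreases by at least $\lambda^{-i}/L_i(t)$. By Lemma \ref{lem-geo}(i), the later terms change by at most $C\lambda^{-i-1}/L_i(t)$ in total, with $C$ independent of $\lambda\ge1$. Thus $\omega(hg)\le\omega(h)$ once $\lambda\ge C$.

The set $\{\omega\le\lambda^{-d}\}$ lies in $Q_t(1)$, so it is stable under the reductions of Lemma \ref{lem-gro}(ii). It contains $Q_t(\delta)$ for some fixed $\delta>0$. The reductions terminate because the monomials are well-ordered.
\end{proof}

Let $n(t)$ be the number of standard monomials $(h,j)$ with $h\in Q_t(1)$. Lemma \ref{lem-lyap} gives $W(Q_t(\delta),t)\le(\#A)^{n(t)}$. On the other hand, sums of distinct sets of standard monomials are distinct modulo $J$, since otherwise the largest monomial in their difference would be reducible. Hence $W(Q_t(1),t)\ge2^{n(t)}$.

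Let $\mathcal I$ be the family of sets $\{i:\ |h_i|\ge b_*\}$, where $(h,j)$ runs over the standard monomials. If $N$ is infinite, $\mathcal I$ has a non-empty member. Lemmas \ref{lem-W} and \ref{lem-gro}(i) then give
\begin{equation}\label{hilb}
\log V_p(t)\asymp n(t)\asymp\max_{I\in\mathcal I}\prod_{i\in I}L_i(t).
\end{equation}

\subsection{The groups $G_\ell$}

Take $G=G_\ell$ and $S=(u,x,y)$, with all $\alpha_i$ infinite. Write $t=r^2$ with $r$ a large integer. The module $N\subset\mathbb Q(z_1,\dots,z_\ell)$ is generated by $1$. A Malcev basis of $H$ consists of $y$ and the multiplications by $z_1,\dots,z_\ell$, with scales $r$ and $r,r^2,\dots,r^\ell$. For $b\ge0$,
$$y^b(1)=P_b:=\prod_{j=0}^{b-1}(1-\zeta_j),\qquad\zeta_j=\psi^j(z_1)=\prod_{i=1}^\ell z_i^{\binom j{i-1}}.$$

We view Laurent polynomials as functions of $\theta\in(\mathbb R/\Z)^\ell$ through $z_i=\mathbf e(\theta_i)$, where $\mathbf e(\theta)=e^{2\pi\sqrt{-1}\,\theta}$. Set
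$$w=\sum_{b=0}^r|P_b|^2\ge1,\qquad I(r)=\int\log w\,d\theta.$$

\begin{pro}\label{pro-det}
For $p$ large, $\log V_p(r^2)\asymp r^{\ell(\ell+1)/2}\,(\log r+I(r))$.
\end{pro}

\begin{proof}
Let $\Delta_K=\{m\in\Z^\ell:\ |m_i|\le Kr^i\}$. The exponent of any product of distinct $\zeta_j$, $j<r$, lies in $\Delta_1$. Let $\mathcal W(K,M)$ be the set of sums $\sum_{b=0}^rc_bP_b$, where each $c_b$ has exponents in $\Delta_K$ and integer coefficients bounded by $M$. The set $\{z^my^b:\ m\in\Delta_K,\ 0\le b\le r\}$ lies in a box $Q_t(C)$ and contains $y^{\lfloor r/2\rfloor}Q_t(\delta)$ for some $\delta>0$. By Lemma \ref{lem-W}, we may therefore estimate $\log\#\mathcal W(K,M)$ for any fixed $K\ge1$ and any $M\in[r,r^C]$.

{\em Upper bound.} An element $f$ of $\mathcal W(1,r)$ has exponents in $\Delta_2$ and satisfies $|f|\le r^Cw^{1/2}$. Let $\Theta$ be a coset of the finite subgroup $\prod_i(4r^i+1)^{-1}\Z/\Z$ of the torus. By Parseval's identity on $\Theta$, two distinct elements of $\mathcal W(1,r)$ differ by at least $1$ at some point of $\Theta$. Tile $\mathbb C$ by squares of side $1/2$. Then $f$ is determined by the tiles that contain its values on $\Theta$, whence
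$$\log\#\mathcal W(1,r)\le\sum_{\theta\in\Theta}(C\log r+\log w(\theta)).$$
Averaging over the cosets bounds the left side by $\#\Delta_2\,(C\log r+I(r))$.

{\em Lower bound.} Consider the real linear map $\mathcal A:(c_b)_0^r\mapsto\sum c_bP_b\in\mathbb R^{\Delta_3}$, where $c_0\in\mathbb R^{\Delta_3}$ and $c_b\in\mathbb R^{\Delta_2}$ for $b\ge1$. Since $P_0=1$, we have $\mathcal A\mathcal A^*\ge\mathrm{Id}$. For $\varphi\in\mathbb R^{\Delta_1}$, the components of $\mathcal A^*\varphi$ are the polynomials $\varphi\overline{P_b}$, so $\|\mathcal A^*\varphi\|^2=\int|\varphi|^2w$.

Let $(\varphi_j)$ be an orthonormal eigenbasis of the compression of $\mathcal A\mathcal A^*$ to $\mathbb R^{\Delta_1}$. The Schur complement of this block is at least $\mathrm{Id}$, and $\sum_j|\varphi_j(\theta)|^2=\#\Delta_1$ for every $\theta$. As in the proof of Szeg\H o's theorem, Jensen's inequality gives
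$$\log\det\mathcal A\mathcal A^*\ge\sum_j\log\int|\varphi_j|^2w\ge\sum_j\int|\varphi_j|^2\log w=\#\Delta_1\,I(r).$$

Put $m=\#\Delta_3$ and $M=r\sqrt m$. The ball of radius $M$ in $\mathbb R^m$ contains $[-r,r]^m$. So the image under $\mathcal A$ of the ball of radius $M$ is an ellipsoid of volume at least $(2r)^m\exp(\#\Delta_1I(r)/2)$. A symmetric convex body of volume $v$ in $\mathbb R^m$ contains at least $2^{-m}v$ integer points (Blichfeldt's principle). Hence at least $r^m\exp(\#\Delta_1I(r)/2)$ integer polynomials $f$ can be written as $\sum c_bP_b$ with real coefficients bounded by $M$.

It remains to make the $c_b$ integral. For $b=r,r-1,\dots,1$ in turn, round the coefficients of $c_b$ to the nearest integers, and add the remainder, multiplied by $1-\zeta_{b-1}$, to $c_{b-1}$. This does not change the sum. Coefficients stay below $M+2$ and exponents stay in $\Delta_4$. At the end, $c_0=f-\sum_{b\ge1}c_bP_b$ is integral as well. So all these $f$ lie in $\mathcal W(4,M+2)$.
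\end{proof}

\begin{pro}\label{pro-weyl}
$I(r)\asymp(\log r)^2$ if $\ell=2$, and $I(r)\asymp r^{1/2}$ if $\ell\ge3$.
\end{pro}

\begin{proof}
Put $S_b=\log|P_b|$ and $S^*=\max_{0\le b\le r}S_b\ge0$. Then $I(r)=2\int S^*+O(\log r)$. Recall the Fourier series
$$\log|1-\mathbf e(\theta)|=-\sum_{m\ne0}\frac{\mathbf e(m\theta)}{2|m|}.$$
It shows that $S_b$ has mean zero in the variable $\theta_1$. Hence, for any fixed $\theta_2,\dots,\theta_\ell$ and any $b\le r$,
\begin{equation}\label{half}
\int S^*\,d\theta_1\ge\frac12\int|S_b|\,d\theta_1.
\end{equation}

{\em The case $\ell=2$.} Here $\zeta_j=\mathbf e(\theta_1+j\theta_2)$. Let $\rho=1-1/r$. For $|\zeta|=1$ we have $\rho|1-\zeta|^2\le|1-\rho\zeta|^2$. Expanding $\log|1-\rho\zeta_j|$ and summing over $j$ gives
$$S^*\le C+\sum_{m\ge1}\frac{\rho^m}m\min\Big\{r,\frac1{|\sin\pi m\theta_2|}\Big\}.$$
Each minimum has integral at most $C\log r$, and $\sum\rho^m/m=\log r$. This gives the upper bound.

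For the lower bound, consider $\theta_2=m'/m+\eta$, where $1\le m'\le m\le r^{1/8}$, $\gcd(m,m')=1$ and $r^{-1}\le\eta\le r^{-1/2}$. These arcs are disjoint. Take $b=\lfloor1/(2m\eta)\rfloor\le r$. The $m$-th Fourier coefficient of $S_b$ in $\theta_1$ has modulus
$$\frac1{2m}\,\frac{|\sin\pi bm\eta|}{|\sin\pi m\eta|}\ge\frac c{m^2\eta}.$$
Use (\ref{half}), integrate in $\eta$, and sum over the fractions. With $\phi$ denoting Euler's function, we obtain
$$\int S^*\ge c\log r\sum_{m\le r^{1/8}}\phi(m)m^{-2}\ge c(\log r)^2.$$

{\em The case $\ell\ge3$.} The variables $\zeta_j$ are uniform on the circle and pairwise independent, so $\|S_b\|_2^2=cb$. The $m$-th Fourier coefficient of $S_b$ in $\theta_1$ is $-W_m/(2|m|)$, where $W_m=\sum_{j<b}(\zeta_j/z_1)^m$. The equations
$$j_1+j_2=j_3+j_4,\qquad\tbinom{j_1}2+\tbinom{j_2}2=\tbinom{j_3}2+\tbinom{j_4}2$$
force $\{j_1,j_2\}=\{j_3,j_4\}$. Hence $\|W_m\|_4^4\le2b^2$. The Hausdorff--Young inequality in $\theta_1$, followed by Minkowski's inequality in the other variables, gives
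$$\|S_b\|_4^{4/3}\le\sum_{m\ne0}|m|^{-4/3}\|W_m\|_4^{4/3}\le Cb^{2/3}.$$
Thus $\|S_r\|_1\ge\|S_r\|_2^3/\|S_r\|_4^2\ge c\,r^{1/2}$, and (\ref{half}) gives the lower bound.

The automorphism $\psi$ preserves Haar measure on the torus, so $S_{b+b'}-S_{b'}$ has the same law as $S_b$. Splitting $[0,b)$ into dyadic intervals, at most one of each length, we find
$$\|S^*\|_4\le\sum_{2^i\le r}(r/2^i)^{1/4}\|S_{2^i}\|_4\le Cr^{1/2}.\qedhere$$
\end{proof}

\begin{rem}
For $\ell=2$, the weaker fact $I(r)=o(r)$ corresponds to the vanishing of the entropy of the algebraic action of the Heisenberg group defined by $1-x-y$. Zero entropy examples of this kind are discussed by Lind and Schmidt \cite{LS}.
\end{rem}

\section{Random walk upper bounds}

\subsection{An isoperimetric inequality for nilpotent subgroups}

For a finitely supported probability measure $\nu$ on a group $\Gamma$, set
$$\delta_\nu(g)=\frac12\sum_{x\in\Gamma}|\nu(xg)-\nu(x)|.$$
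Then $\delta_\nu(g^{-1})=\delta_\nu(g)$ and $\delta_\nu(gh)\le\delta_\nu(g)+\delta_\nu(h)$.

Call a sequence $\sigma_1,\dots,\sigma_m$ in $\Gamma$ {\em lacunary} if no $\sigma_i$ equals $g^{-1}g'$ with
$$g,g'\in\{\sigma_1^{j_1}\cdots\sigma_{i-1}^{j_{i-1}}:\ j_1,\dots,j_{i-1}\in\{0,\pm1\}\}.$$
The next two results are proved in Section \ref{sec-iso}. In both, $v=\#\supp\nu$.

\begin{pro}\label{pro-lac}
If $\sigma_1,\dots,\sigma_m$ is lacunary and $\delta_\nu(\sigma_i)\le1/100$ for all $i$, then $m\le3\log v$.
\end{pro}

\begin{theo}\label{th-iso}
For all integers $s,K\ge1$ there are $\epsilon=\epsilon(s)>0$ and $C=C(s,K)$ with the following property. Let $\Sigma$ be a finite subset of a group $\Gamma$ that generates a nilpotent subgroup of class at most $s$. Let $R\ge2$ be an integer. If $\log v\le R^K$ and
$$\delta_\nu(\sigma^j)\le\epsilon\qquad\mbox{for all }\sigma\in\Sigma,\ |j|\le R,$$
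then $\#\Sigma^{[R^K]}\le v^C$.
\end{theo}

Subadditivity of $\delta_\nu$ controls only products of a bounded number of the elements $\sigma^j$. The theorem controls products of polynomial length, with no loss depending on $\#\Sigma$.

\subsection{Consequences for confined paths}

\begin{pro}\label{pro-FK}
For each $p$ there are $\epsilon_0,c>0$ such that, for $t\ge2$, every $\nu$ on $G$ with $\delta_\nu\le\epsilon_0$ on $B(t)$ satisfies $\#\supp\nu\ge V_p(t)^c$.
\end{pro}

\begin{proof}
Let $v=\#\supp\nu$ and $R=\lfloor t^{1/2}\rfloor+1$. Take $K$ and $\Sigma_t$ from Proposition \ref{pro-conj}. For $\sigma\in\Sigma_t$ and $|j|\le R$, the element $\sigma^j=\hat hu^j\hat h^{-1}$ lies in $B(t)^C$. So $\delta_\nu(\sigma^j)\le C\epsilon_0\le\epsilon$ if $\epsilon_0$ is small.

Since $\#\Sigma_t\le t^C$, Lemma \ref{lem-coll}(ii) gives $\log\#\Sigma_t^{[t^K]}\le R^{K'}$ for some fixed $K'\ge2K$. Hence $\#\Sigma_t^{[t^K]}\le v^C$. This is immediate if $\log v>R^{K'}$, and otherwise it is Theorem \ref{th-iso}.

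Finally, $\delta_\nu(g)<1$ implies $g\in(\supp\nu)^{-1}\supp\nu$. Thus $v^2\ge\#B(t)\ge t^{1/2}$, and Proposition \ref{pro-conj} gives $V_p(t)\le v^C$.
\end{proof}

\subsection{Return probability upper bounds}

Write $\mu=\mu_{S,a}$, $f_g(x)=f(xg)$ and $\mathcal E(f)=\frac12\sum_g\|f_g-f\|_2^2\,\mu(g)$. By \cite[Lemma 4.4]{SCZ}, for $m\ne0$,
$$\|f_{s_i^m}-f\|_2^2\le Cm^2\Big(\sum_{|j|\le|m|}j^2\mu_i(j)\Big)^{-1}\mathcal E(f).$$
Together with the elementary bound $\|f_g-f\|_2^2\le C|g|_S^2\,\mathcal E(f)$, this yields the pseudo-Poincar\'e inequality
$$\|f_g-f\|_2^2\le Ct\,\mathcal E(f),\qquad g\in B(t).$$
For $\nu=f^2/\|f\|_2^2$, the Cauchy--Schwarz inequality gives $\delta_\nu(g)\le\|f_g-f\|_2/\|f\|_2$. Hence Proposition \ref{pro-FK} implies
\begin{equation}\label{FK}
\#\supp f<V_p(t)^c\quad\Longrightarrow\quad\mathcal E(f)\ge(c/t)\|f\|_2^2.
\end{equation}

The following lemma is standard, see \cite{Co}. It holds on any group.

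\begin{lem}\label{lem-nash}
If $\mathcal E(f)\ge\lambda\|f\|_2^2$ whenever $\#\supp f<v$, then
$$\mu^{(2n)}(e)\le2/v+\exp(-2\mu(e)\lambda n).$$
\end{lem}

\begin{proof}
Let $q_n=\mu^{(2n)}(e)=\|\mu^{(n)}\|_2^2$, which is non-increasing. The function $f=(\mu^{(n)}-1/v)_+$ is supported on fewer than $v$ points, and $\|f\|_2^2\ge q_n-2/v$. The spectrum of convolution by $\mu$ lies in $[2\mu(e)-1,1]$. Hence
$$q_n-q_{n+1}\ge2\mu(e)\mathcal E(\mu^{(n)})\ge2\mu(e)\mathcal E(f)\ge2\mu(e)\lambda(q_n-2/v).$$
Iterate this inequality as long as $q_n>2/v$.
\end{proof}

Let $\Psi(n)=\inf_{t\ge2}\{n/t+\log V_p(t)\}$. For large $n$, let $t_n=\sup\{t:\ t\log V_p(t)\le n\}$. Taking $t=t_n/2$ shows that $\Psi(n)\le4n/t_n$. Applying (\ref{FK}) and Lemma \ref{lem-nash} with $t=2t_n$ gives
\begin{equation}\label{upper}
\mu^{(2n)}(e)\le3\exp(-cn/t_n)\le3\exp(-c\Psi(n)).
\end{equation}

\section{Test functions and return probability lower bounds}\label{sec-low}

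\subsection{Lifting a test function}

\begin{lem}\label{lem-lift}
Let $N$ be a nilpotent normal subgroup of a group $\Gamma$, and let $Y\subset\Gamma$ be finite. Let $\varphi\ge0$ be a function on $\Gamma/N$ with finite support $\Omega\ne\emptyset$. Choose lifts $\hat h$ of the points $h\in\Omega$, and set
$$Z=\{e\}\cup\big\{\hat h\,y\,(\widehat{h\bar y})^{-1}:\ y\in Y^{\pm1},\ h\in\Omega,\ h\bar y\in\Omega\big\}\subset N.$$
For each $\eta\in(0,1)$ there are $j\le(2\#Z/\eta)^C$ and a function $f\ge0$, with support $Z^j\hat\Omega$, such that
$$\frac{\|f_y-f\|_q}{\|f\|_q}\le\frac{\|\varphi_{\bar y}-\varphi\|_q}{\|\varphi\|_q}+(2\eta)^{1/q},\qquad y\in Y,\quad q=1,2.$$
The constant $C$ depends only on the class of $N$.
\end{lem}

\begin{proof}
The set $Z$ is symmetric. By Lemma \ref{lem-coll}(ii), the inequality $\#Z^{j+1}>(1+\eta)\#Z^j$ cannot hold for all $j\le(2\#Z/\eta)^C$. Choose $j$ for which it fails. Then $\#(Z^jz\triangle Z^j)\le2\eta\#Z^j$ for every $z\in Z$.

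Set $f(g\hat h)=\mathbf 1_{Z^j}(g)\varphi(h)$ for $g\in N$ and $h\in\Omega$, and $f=0$ elsewhere. If $h,h\bar y\in\Omega$ and $z=\hat hy(\widehat{h\bar y})^{-1}$, then
$$(f_y-f)(g\hat h)=\mathbf 1_{Z^j}(gz)\big(\varphi(h\bar y)-\varphi(h)\big)+\big(\mathbf 1_{Z^j}(gz)-\mathbf 1_{Z^j}(g)\big)\varphi(h).$$
The fiber over any other $h$ contributes exactly $\#Z^j\,|\varphi(h\bar y)-\varphi(h)|^q$ to $\|f_y-f\|_q^q$. Since $\|f\|_q^q=\#Z^j\|\varphi\|_q^q$, the triangle inequality concludes the proof.
\end{proof}

\begin{pro}\label{pro-test}
If $p$ is large enough, then for each $t\ge2$ there is a non-zero function $f\ge0$ on $G$ with $\#\supp f\le V_p(t)$ and
$$\|f_{s_i^m}-f\|_q\le C\Big(\frac{|m|}{F_i(t)}+t^{-1/2}\Big)\|f\|_q,\qquad m\in\Z,\ 1\le i\le k,\ q=1,2.$$
\end{pro}

\begin{proof}
On $H$, let $\varphi(h)=(1-|h|_t)_+$. By Lemma \ref{lem-geo}(i)--(ii), $|\varphi_{\bar y}-\varphi|\le C/F_y(t)$. Also $\varphi\ge1/2$ on a fixed proportion of its support. Hence $\|\varphi_{\bar y}-\varphi\|_q\le C\|\varphi\|_q/F_y(t)$.

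Apply Lemma \ref{lem-lift} on $G_0$, with the lifts of Section \ref{sec-coord} and $\eta=\min_yF_y(t)^{-2}$. We obtain $j\le t^C$ and $f$ with $\|f_y-f\|_q\le C\|f\|_q/F_y(t)$ for $y\in Y$. Extend $f$ to $G$ by $f(g\tau)=f(g)$ for $g\in G_0$ and $\tau\in T$. The stated inequality follows from (\ref{schreier}).

By Lemma \ref{lem-geo}(iv), $Z\subset N\cap B(t)^C$. Each element of $B(t)$ is joined to $e$ by a path of length at most $t^C$ inside $B(t)$. So each point of the support $Z^j\hat\Omega T$ is the endpoint of a path of length at most $t^C$ inside $B(t)^CN$.
\end{proof}

\subsection{Proofs of Theorems \ref{th-main2}, \ref{th-tor} and \ref{th-exa}}

\begin{proof}[Proof of Theorem \ref{th-main2}]
Suppose that $f\neq0$ has finite support and $\lambda=\mathcal E(f)/\|f\|_2^2\le1$. The spectral theorem and Jensen's inequality give
\begin{equation}\label{lower}
(1-\lambda)^{2n}\le\frac{\langle f*\mu^{(2n)},f\rangle}{\|f\|_2^2}\le\mu^{(2n)}(e)\frac{\|f\|_1^2}{\|f\|_2^2}\le\mu^{(2n)}(e)\,\#\supp f.
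\end{equation}

By the choice of $F_i$, we have $\sum_m\mu_i(m)\min\{1,m^2/F_i(t)^2\}\le C/t$. So the function of Proposition \ref{pro-test} has $\lambda\le C/t$. For large $t$, (\ref{lower}) yields
$$-\log\mu^{(2n)}(e)\le Cn/t+\log V_p(t).$$
For bounded $t$, the same follows from $\mu^{(2n)}(e)\ge\mu(e)^{2n}$. Since $V_p(t)\ge t^{1/2}$, the function $\Psi$ tends to infinity. Combining this with (\ref{upper}), we get $-\log\mu^{(2n)}(e)\asymp\Psi(n)$. Odd times are covered by $\mu(e)\mu^{(2n)}(e)\le\mu^{(2n+1)}(e)\le\mu^{(2n)}(e)$.

Now let all $\alpha_i$ be infinite, so that $B(t)$ is the ball of radius $t^{1/2}$. The uniform measure $\nu$ on a set realizing $\Fol_G(r)$ has $\delta_\nu(g)\le|g|_S/r$. So Proposition \ref{pro-FK} gives $\Fol_G(r)\ge V_p(\epsilon_0^2r^2)^c$ for large $r$. Conversely, apply the co-area formula to the function of Proposition \ref{pro-test} with $q=1$ and $t=Cr^2$. One of its level sets shows that $\Fol_G(r)\le V_p(Cr^2)$.
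\end{proof}

\begin{proof}[Proof of Theorems \ref{th-tor} and \ref{th-exa}]
If $\log V_p(t)\asymp t^D(\log t)^{D'}$ with $D>0$, then
$$\Psi(n)\asymp n^{D/(D+1)}(\log n)^{D'/(D+1)}.$$
Theorem \ref{th-tor} thus follows from (\ref{hilb}) and the description of the $L_i$ in Section \ref{sec-coord}. For Theorem \ref{th-exa}, Propositions \ref{pro-det} and \ref{pro-weyl} give $(D,D')=(3/2,2)$ if $\ell=2$, and $(D,D')=(\gamma/2,0)$ if $\ell\ge3$.
\end{proof}

\section{Polycyclic quotients}

In this section $H$ denotes a virtually polycyclic group with a fixed word length. We use three classical facts, see \cite{Ha,Ro}.
\begin{itemize}
\item The ring $\Z H$ is Noetherian.
\item $H$ has a torsion-free normal subgroup $H_0$ of finite index such that $[H_0,H_0]$ is nilpotent.
\item If $N$ is a nilpotent normal subgroup of $\Gamma$ and $\Gamma/[N,N]$ is nilpotent, then $\Gamma$ is nilpotent (Hall's criterion).
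\end{itemize}

\subsection{A dichotomy for modules}

\begin{lem}\label{lem-X}
If $H$ is not virtually nilpotent, it has an infinite free abelian normal subgroup $X$ with the following property. For each non-zero homomorphism $\lambda:X\to\Z$ there is $c>0$ such that, for all large $r$, $\lambda$ takes at least $e^{cr}$ values on the elements of $X$ of length at most $r$ in $H$.
\end{lem}

\begin{proof}
Consider the groups $\gamma_j(\Gamma)$, where $j\ge2$ and $\Gamma\subset H_0$ is normal of finite index in $H$. Choose one of minimal Hirsch length, $P=\gamma_j(\Gamma)$. It is normal in $H$, torsion-free, nilpotent and infinite. If $\Gamma'\subset\Gamma$ is normal of finite index in $H$, then $[P,\Gamma']\supset\gamma_{j+1}(\Gamma')$ has finite index in $P$. So no non-zero element of $\mathrm{Hom}(P,\Z)$ is fixed by a subgroup of finite index in $H$.

We first prove the counting property for $P$. Let $0\ne\lambda\in\mathrm{Hom}(P,\Z)$, and let $\Lambda$ be the lattice spanned by its $H$-orbit. We claim that some $g\in H$ acts on $\Lambda$ with spectral radius $\rho>1$. Suppose not, and let $\zeta$ be an eigenvalue of an element that acts trivially on $\Lambda/3\Lambda$. Then $(\zeta-1)/3$ is an algebraic integer all of whose conjugates have modulus at most $2/3$, so $\zeta=1$. A subgroup of finite index therefore acts unipotently. By Kolchin's theorem it fixes a non-zero vector, which is a contradiction.

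Consider the integers $\lambda(hg^nzg^{-n}h^{-1})$. Here $z$ ranges over a finite generating set of $P$, and $h$ ranges over a finite set whose translates of $\lambda$ span $\Lambda$. For each $n$, the largest of their absolute values is comparable to the norm of the action of $g^n$ on $\Lambda$, hence to $n^b\rho^n$ for some $b\ge0$. Along an arithmetic progression with large enough step, these maxima at least double from one term to the next.

One pair $(h,z)$ realizes the maximum for at least $cr$ terms $n\le r$ of the progression. The corresponding integers have distinct subset sums. Each such sum is the value of $\lambda$ at $h\big(\prod_ng^nzg^{-n}\big)h^{-1}$. Taken in increasing order of $n$, this product has length at most $Cr$. This proves the property for $P$.

Let $X=\gamma_s(P)$ be the last non-trivial term of the lower central series of $P$. If $0\ne\lambda\in\mathrm{Hom}(X,\Z)$, then $z\mapsto\lambda([z,z_2,\dots,z_s])$ is a non-zero homomorphism on $P$ for some fixed $z_2,\dots,z_s\in P$. The commutator has length at most $C(|z|+1)$, so the property passes to $X$.
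\end{proof}

Let $M$ be a finitely generated $\Z H$-module. Call $M$ {\em small} if it has a finite series of submodules such that $H$ acts on each factor through a virtually nilpotent group. Call $M$ {\em large} if there are $u\in M$ and $c>0$ such that, for all large $r$, the set $\{hu:\ |h|\le r\}$ contains a lacunary sequence of length at least $e^{cr}$. A module that has a large submodule or a large quotient is large.

\begin{pro}\label{pro-dich}
Every finitely generated $\Z H$-module is small or large.
\end{pro}

\begin{proof}
We use induction on the Hirsch length of $H$, and we may assume that $H$ is not virtually nilpotent. It suffices to show that a non-zero module $M$ that is not large has a non-zero small submodule. Indeed, we can then apply this to the quotient by a maximal small submodule.

Let $X$ be as in Lemma \ref{lem-X}. Since $\Z X$ is commutative and Noetherian, some $u\in M$ has a prime annihilator in $\Z X$. Identify $\Z Xu$ with the quotient domain. Let $\mathbb K$ be its field of fractions, and let $\bar X$ be the image of $X$ in $\mathbb K^*$.

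Suppose that $\bar X$ is finite, of order $m$. The fixed points of the normal subgroup $X^m$ form a non-zero submodule of $M$. It is a module over $H/X^m$ and it is not large, so it is small by induction.

Suppose that $\bar X$ is infinite. We show that $M$ is then large, a contradiction. Since $\bar X$ is finitely generated, the common kernel in $\bar X$ of all discrete valuations of $\mathbb K$ is already cut out by finitely many of them. This kernel consists of elements of a finite field or of units of a number field. In the second case, add the archimedean absolute values of that number field, extended to $\mathbb K$ through embeddings in $\mathbb C$. We obtain absolute values $|\cdot|_1,\dots,|\cdot|_q$ such that only finitely many $z\in\bar X$ have all $\log|z|_i$ close to $0$. Hence each unit cube of $\mathbb R^q$ has boundedly many preimages under the homomorphism $z\mapsto(\log|z|_i)_1^q$.

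By Lemma \ref{lem-X}, the elements of $X$ of length at most $r$ have at least $e^{cr}$ images in $\bar X$. So for some $i$, the values of $\log|\cdot|_i$ on these images meet at least $e^{c'r}$ intervals of the form $[n,n+1)$. We can thus select $e^{c''r}$ images $z_1,z_2,\dots$ with $|z_{j+1}|_i\ge4|z_j|_i$. Then $|z_j|_i>2\sum_{j'<j}|z_{j'}|_i$, so the sequence is lacunary in the additive group of $\mathbb K$.
\end{proof}

\subsection{Proofs of Theorem \ref{th-main1} and Corollary \ref{cor-tor}}

\begin{proof}[Proof of Theorem \ref{th-main1}]
Put $H=G/N$ and $M=N/[N,N]$. The module $M$ is finitely generated because $H$ is finitely presented.

Suppose that $M$ is small. Let $P$ be the intersection of $[H_0,H_0]$ with the kernels of the actions on the factors of $M$. Then $P$ is nilpotent and normal, it acts unipotently on $M$, and $H/P$ is virtually nilpotent. By Hall's criterion, the preimage of $P$ in $G$ is nilpotent. We take it as the new $N$, and (\ref{PhiFol}) follows from Theorem \ref{th-main2}.

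Suppose that $M$ is large. A lacunary sequence in $M$ lifts to a lacunary sequence in $N$. So the ball of radius $r$ in $G$ contains one of length $e^{cr}$. By Proposition \ref{pro-lac}, every $\nu$ with $\delta_\nu\le1/100$ on this ball has $\log\#\supp\nu\ge e^{cr}/3$. This gives $\log\log\Fol_G(r)\ge cr$. Arguing as for (\ref{FK}) and using Lemma \ref{lem-nash}, we also get
$$\Phi_G(n)\le2\exp(-e^{cr}/3)+\exp(-cn/r^2).$$
We take $r=C\log n$ to obtain the upper bound on $\Phi_G$.

For the converse bounds, recall that $\Phi_H(n)\ge\exp(-Cn^{1/3})$ \cite{Al}. By Lemma \ref{lem-nash} on $H$, with $n=r^3$, there is a function $\varphi\ge0$ with $\#\supp\varphi\le e^{Cr}$ and $\|\varphi_{\bar s_i}-\varphi\|_2\le(C/r)\|\varphi\|_2$ for all $i$. Lemma \ref{lem-lift} with $\eta=r^{-2}$, together with Lemma \ref{lem-coll}(ii), gives a function $f$ on $G$ with
$$\log\#\supp f\le e^{Cr},\qquad\|f_{s_i}-f\|_2\le(C/r)\|f\|_2.$$
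The co-area formula for $f^2$ yields $\log\log\Fol_G(r)\le Cr$. Inequality (\ref{lower}) with $r=\lfloor c\log n\rfloor$ yields $-\log\Phi_G(n)\le Cn/(\log n)^2$. Both sides of (\ref{PhiFol}) are therefore of order $n/(\log n)^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-tor}]
We may assume that $M=N$ is small. Let $m$ be its exponent, and let $P$ be as above. A unipotent group of automorphisms of $N$ has finite exponent, so the finitely generated nilpotent group $P$ acts on $N$ through a finite group. Replacing $P$ by the kernel of this action, we may assume that $P$ centralizes $N$.

The preimage of $P$ in $G$ is then $NP_1$, where $P_1$ is finitely generated and nilpotent and $N$ is central in $NP_1$. The $m$-th powers of the elements of $NP_1$ generate a normal subgroup $P_2$ of $G$ that has finite index in $P_1$. The group $G'=G/P_2$ is an extension of an abelian torsion group by a virtually nilpotent group. So either $G'$ has polynomial growth or Theorem \ref{th-tor} applies to it.

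The map $G\to H\times G'$ has finite kernel $N\cap P_2$. Return probabilities can only increase, up to $\simeq$, when one passes to a quotient or to a finitely generated subgroup, and finite kernels do not affect them \cite{PSC}. Hence, up to $\simeq$, $\Phi_G$ lies between $\Phi_H\Phi_{G'}$ and $\min\{\Phi_H,\Phi_{G'}\}$. If $H$ has exponential growth, then $\Phi_H(n)\simeq\exp(-n^{1/3})$. So $\Phi_G(n)\simeq\exp(-n^{d/(d+2)})$ for an integer $d$, unless both $H$ and $G'$ have polynomial growth. In that case $G$ has polynomial growth too, and $\Phi_G(n)\simeq n^{-d/2}$.
\end{proof}

\section{Proofs regarding the isoperimetric inequality}\label{sec-iso}

It remains to prove Proposition \ref{pro-lac} and Theorem \ref{th-iso}. Throughout, $\nu$ is a probability measure on a group $\Gamma$ whose support has $v$ points.

\subsection{An entropy bound}

Let $\mathsf h(\epsilon)=-\epsilon\log\epsilon-(1-\epsilon)\log(1-\epsilon)$, and let $\Ent$ denote Shannon entropy.

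\begin{lem}\label{lem-sweep}
Let $R\ge1$ be an integer. Assume that $\delta_\nu(\sigma_i^j)\le\epsilon\le1/2$ for $1\le i\le m$ and $|j|\le R$. Let $U_1,\dots,U_m$ be independent and uniform on $\{-R,\dots,R\}$. For $J\subset\{1,\dots,m\}$, let $\rho(J)$ be the largest atom of the law of the ordered product $\prod_{i\in J}\sigma_i^{U_i}$. Then there is a random set $I$ with $\mathbf P(i\in I)\ge1-\epsilon$ for every $i$ and
$$\mathbf E\log\frac1{\rho(I)}\le\log v+m\,\mathsf h(\epsilon).$$
\end{lem}

\begin{proof}
We make one Metropolis step along each $\sigma_i$ in turn. Let $X_0$ have law $\nu$ and be independent of the $U_i$. Given $X_{i-1}=x$, with probability $\min\{1,\nu(x\sigma_i^{U_i})/\nu(x)\}$ set $X_i=x\sigma_i^{U_i}$ and put $i$ in $I$. Otherwise set $X_i=x$.

The proposal is symmetric, so every $X_i$ has law $\nu$. Consequently $\mathbf P(i\in I)=1-\mathbf E\,\delta_\nu(\sigma_i^{U_i})\ge1-\epsilon$. On the event $I=J$ we have $X_m=X_0\prod_{i\in J}\sigma_i^{U_i}$. Hence
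$$\mathbf P(I=J,\ X_m=x\mid X_0)\le\rho(J)\qquad\mbox{for all }J,x.$$
It follows that $\mathbf E\log(1/\rho(I))\le\Ent(I,X_m\mid X_0)\le m\,\mathsf h(\epsilon)+\log v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-lac}]
Take $R=1$, and let $i$ be the largest element of a set $J$. Suppose that two exponent vectors in $\{0,\pm1\}^J$ give the same product. By lacunarity, their $i$-th entries cannot differ by exactly $1$. So a given product allows at most two values of this entry, and induction on $\#J$ gives $\rho(J)\le(2/3)^{\#J}$. By Lemma \ref{lem-sweep},
$$\log v\ge m\big(0.99\log(3/2)-\mathsf h(0.01)\big)\ge m/3.\qedhere$$
\end{proof}

\subsection{Abelian quotients}

The use of lexicographically least representatives in the next proof is taken from Gyarmati, Matolcsi and Ruzsa \cite{GMR}. The entropy step is Shearer's inequality.

\begin{lem}\label{lem-ab}
Let $R\ge2$ be an integer, and assume that $\delta_\nu(\sigma_i^j)\le1/2$ for $1\le i\le m$ and $|j|\le R$. Let $\pi$ be a homomorphism from $\langle\sigma_1,\dots,\sigma_m\rangle$ to an abelian group. Then, for every integer $b\ge1$,
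$$\#\Big\{\sum_{i=1}^mj_i\pi(\sigma_i):\ |j_i|\le R^b\Big\}\le(4^mv)^{2b}.$$
\end{lem}

\begin{proof}
By expansion in base $R$, it suffices to treat $b=1$. For $J\subset\{1,\dots,m\}$, let
$$\mathcal S(J)=\Big\{\sum_{i\in J}j_i\pi(\sigma_i):\ |j_i|\le R\Big\}.$$
Suppose that some element of $\mathcal S(J)$ is represented by $q$ exponent vectors. Add each of them to one fixed representative of each element of $\mathcal S(J)$. This produces $q\,\#\mathcal S(J)$ distinct vectors in $\{-2R,\dots,2R\}^J$. Hence $\rho(J)\le2^m/\#\mathcal S(J)$, and Lemma \ref{lem-sweep} gives
\begin{equation}\label{ESJ}
\mathbf E\log\#\mathcal S(I)\le\log(4^mv).
\end{equation}

Let $\xi=(\xi_i)_1^m$ be the lexicographically least representative of a uniform random element of $\mathcal S=\mathcal S(\{1,\dots,m\})$. For each $J$, the vector $(\xi_i)_{i\in J}$ is the least representative of its own sum in $\mathcal S(J)$. Otherwise we could change these coordinates and decrease $\xi$. So this vector takes at most $\#\mathcal S(J)$ values, and
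$$\log\#\mathcal S(J)\ge\Ent\big((\xi_i)_{i\in J}\big)\ge\sum_{i\in J}\Ent(\xi_i\mid\xi_1,\dots,\xi_{i-1}).$$
Average over $J$ with respect to the law of $I$. Since $\mathbf P(i\in I)\ge1/2$, we get
$$\mathbf E\log\#\mathcal S(I)\ge\tfrac12\Ent(\xi)=\tfrac12\log\#\mathcal S.$$
Together with (\ref{ESJ}), this proves the lemma.
\end{proof}

\subsection{End of the proof of Theorem \ref{th-iso}}

We argue by induction on $s$, starting from the trivial group for $s=0$. Constants depend only on $s$ and $K$, and $\epsilon$ is small in terms of $s$ alone.

\medskip
{\em Step 1: few generators suffice.} This step is in the spirit of Chang's lemma \cite{Ch}. Choose a lacunary sequence $\sigma_1,\dots,\sigma_m$ in $\Sigma$ that cannot be extended within $\Sigma$, and let $Z$ be the set of its terms. By Proposition \ref{pro-lac},
\begin{equation}\label{mlog}
m\le3\log v\le3R^K.
\end{equation}
By maximality, $\Sigma\subset Z^{[2m]}$. If $m=0$ there is nothing to prove. Otherwise $\Sigma^{[R^K]}\subset Z^{[L]}$, where $L=R^b$ and $b=2K+3$. We must bound $\#Z^{[L]}$. By (\ref{mlog}), factors of the form $C^m$ are harmless.

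\medskip
{\em Step 2: commutators.} Let $Z'$ be as in Lemma \ref{lem-coll}. Apply Theorem \ref{th-SCZ} to the free nilpotent group of class $s$ on $s$ generators, with $F_y(t)=t$. It shows that $z^j$, for $z\in Z'$ and $|j|\le R$, is a product of at most $C(s)$ powers $\sigma_i^{j'}$ with $|j'|\le R$. Thus $\delta_\nu(z^j)\le C(s)\epsilon$. Since $Z'$ generates a group of class less than $s$, the induction hypothesis gives, for each fixed $K'\ge K$,
\begin{equation}\label{ind}
\#(Z')^{[R^{K'}]}\le v^{C(s-1,K')}.
\end{equation}

\medskip
{\em Step 3: an auxiliary abelian group.} The abelianization of $\langle Z\rangle$ is too coarse for our purpose. A short word can be trivial there without being a short product of commutators. We use instead the elements
$$\tilde\sigma_i=(\sigma_i,\sigma_i^2,\sigma_i^4,\dots,\sigma_i^{2^{s-1}})\in\Gamma^s.$$
The product measure $\nu^{\otimes s}$ is supported on $v^s$ points, and $\delta_{\nu^{\otimes s}}(\tilde\sigma_i^j)\le2^s\epsilon\le1/2$ for $|j|\le R$.

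Let $\mathcal F$ be the free nilpotent group of class $s$ on $m$ letters. Let $\pi:\mathcal F\to\Gamma$ send the letters to the $\sigma_i$, and let $\ab:\mathcal F\to\Z^m$ record the exponent sums. Let $\beta$ be the endomorphism of $\mathcal F$ that squares each letter. The abelianization of $\langle\tilde\sigma_1,\dots,\tilde\sigma_m\rangle$ is $\Z^m/\Lambda$, where
$$\Lambda=\{\ab(g):\ g\in\mathcal F,\ \pi(\beta^jg)=e\mbox{ for }0\le j<s\}.$$

By Lemma \ref{lem-ab}, the integer vectors in $[-L,L]^m$ lie in at most $(4^mv^s)^{2b}$ classes modulo $\Lambda$. Put $q=\prod_{j=2}^s(2-2^j)\ne0$. The group $\Lambda/q\Lambda$ has at most $|q|^m$ elements. By (\ref{mlog}), these vectors therefore lie in at most $v^C$ classes modulo $q\Lambda$.

\medskip
{\em Step 4: short relations.} For $g\in\mathcal F$, set $D_jg=\beta(g)g^{-2^j}$, and let $D=D_s\circ\cdots\circ D_2$. For $s=1$, $D$ is the identity and $q=1$. The map $D$ has three properties.
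\begin{itemize}
\item[(a)] $\ab(Dg)=q\ab(g)$.
\item[(b)] $Dg$ is a word of bounded length in $g,\beta g,\dots,\beta^{s-1}g$.
\item[(c)] $Dg$ depends only on $\ab(g)$.
\end{itemize}
The first two are clear. For (c), note that $\gamma_j(\mathcal F)/\gamma_{j+1}(\mathcal F)$ is central in $\mathcal F/\gamma_{j+1}(\mathcal F)$, and that $\beta$ acts on it as the $2^j$-th power. So $g\equiv g'$ modulo $\gamma_j(\mathcal F)$ implies $D_jg\equiv D_jg'$ modulo $\gamma_{j+1}(\mathcal F)$. We apply this for $j=2,\dots,s$.

Now let $w,w'\in\mathcal F$ have length at most $L$, and suppose that $\ab(w^{-1}w')=q\lambda$ with $\lambda\in\Lambda$. The $\ell^1$-norm of $\lambda$ is at most $2L$. By (c), all $g$ with $\ab(g)=\lambda$ have the same image $g_*=Dg$. Taking $g$ as in the definition of $\Lambda$, we see from (b) that $\pi(g_*)=e$. Taking $g$ of length at most $2L$, we see that $g_*$ has length at most $CL$.

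So $w^{-1}w'g_*^{-1}$ is given by a word of length at most $CL$. By (a) its exponent sums vanish, and its image in $\Gamma$ is $\pi(w)^{-1}\pi(w')$. Lemma \ref{lem-coll}(i) gives
$$\pi(w')\in\pi(w)\,(Z')^{[R^{K'}]}$$
for some $K'$ depending only on $s$ and $K$.

By Step 3, the set $Z^{[L]}$ is therefore covered by $v^C$ translates of $(Z')^{[R^{K'}]}$. Together with (\ref{ind}), this gives $\#Z^{[L]}\le v^C$ and proves Theorem \ref{th-iso}. \qed

\begin{thebibliography}{99}

\bibitem{Al} G. Alexopoulos, A lower estimate for central probabilities on polycyclic groups, {\em Canad. J. Math.} 44 (1992), 897--910.

\bibitem{BCM} G. Baumslag, F. B. Cannonito and C. F. Miller III, Computable algebra and group embeddings, {\em J. Algebra} 69 (1981), 186--212.

\bibitem{Ch} M.-C. Chang, A polynomial bound in Freiman's theorem, {\em Duke Math. J.} 113 (2002), 399--419.

\bibitem{CKSWZ} Z.-Q. Chen, T. Kumagai, L. Saloff-Coste, J. Wang and T. Zheng, Long range random walks and associated geometries on groups of polynomial growth, {\em Ann. Inst. Fourier} 72 (2022), 1249--1304.

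\bibitem{Co} T. Coulhon, Ultracontractivity and Nash type inequalities, {\em J. Funct. Anal.} 141 (1996), 510--539.

\bibitem{CGP} T. Coulhon, A. Grigor'yan and Ch. Pittet, A geometric approach to on-diagonal heat kernel lower bounds on groups, {\em Ann. Inst. Fourier} 51 (2001), 1763--1827.

\bibitem{Er} A. Erschler, Isoperimetry for wreath products of Markov chains and multiplicity of selfintersections of random walks, {\em Probab. Theory Related Fields} 136 (2006), 560--586.

\bibitem{EZ} A. Erschler and T. Zheng, Isoperimetric inequalities, shapes of F\o lner sets and groups with Shalom's property $H_{\rm FD}$, arXiv:1708.04730.

\bibitem{GMR} K. Gyarmati, M. Matolcsi and I. Z. Ruzsa, A superadditivity and submultiplicativity property for cardinalities of sumsets, {\em Combinatorica} 30 (2010), 163--174.

\bibitem{Ha} P. Hall, Finiteness conditions for soluble groups, {\em Proc. London Math. Soc.} (3) 4 (1954), 419--436.

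\bibitem{Ja} L. Jacoboni, Metabelian groups with large return probability, {\em Ann. Inst. Fourier} 69 (2019), 2121--2167.

\bibitem{Ke} H. Kesten, Symmetric random walks on groups, {\em Trans. Amer. Math. Soc.} 92 (1959), 336--354.

\bibitem{KL} P. Kropholler and K. Lorensen, Virtually torsion-free covers of minimax groups, arXiv:1510.07583.

\bibitem{LS} D. Lind and K. Schmidt, A survey of algebraic actions of the discrete Heisenberg group, {\em Russian Math. Surveys} 70 (2015), 657--714.

\bibitem{PSC} Ch. Pittet and L. Saloff-Coste, On the stability of the behavior of random walks on groups, {\em J. Geom. Anal.} 10 (2000), 713--737.

\bibitem{PSCw} Ch. Pittet and L. Saloff-Coste, On random walks on wreath products, {\em Ann. Probab.} 30 (2002), 948--977.

\bibitem{Ro} D. J. S. Robinson, {\em A Course in the Theory of Groups}, second edition, Springer, 1996.

\bibitem{SCZ} L. Saloff-Coste and T. Zheng, Random walks on nilpotent groups driven by measures supported on powers of generators, {\em Groups Geom. Dyn.} 9 (2015), 1047--1129. Statement numbers refer to the arXiv version.

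\bibitem{SCZs} L. Saloff-Coste and T. Zheng, Random walks on free solvable groups, {\em Math. Z.} 279 (2015), 811--848.

\end{thebibliography}

\end{document}
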